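\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\ch}{\boldsymbol{\chi}}
\newcommand{\rd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dv}{\operatorname{div}}
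\newcommand{\rad}{\mathrm{rad}}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\nrm}[1]{\Vert #1\Vert}
\newcommand{\brk}[1]{\langle #1\rangle}
\newcommand{\pfstep}[1]{\par\vspace{0.08in}\noindent{\it #1.}}

\begin{document}

\title[Soliton resolution for global Yang-Mills fields]{Soliton resolution for global solutions of the Yang-Mills equations on $\R^{1+4}$ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a soliton resolution theorem for the energy critical Yang-Mills equations on $\R^{1+4}$, with no assumption on symmetry, size or topological class. Consider a smooth solution which is global forward in time and whose initial curvature has compact support. Outside a set of times of finite logarithmic measure, its curvature decomposes in the energy norm into finitely many Lorentz transformed harmonic connections and radiation. For the group $\mathrm{SU}(2)$ there are no exceptional times if the energy exceeds the topological lower bound by less than twice the ground state energy.

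The main new ingredient is a decay estimate on hyperboloids, which prevents energy from lingering between the solitons and the wave zone.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In this paper we study the long time behavior of large solutions to the Yang-Mills equations on $\R^{1+4}$, the dimension in which the energy is scale invariant. A basic obstacle to a large data theory for these equations is the choice of gauge. Oh \cite{Oh1,Oh2} overcame it on $\R^{1+3}$ by means of the Yang-Mills heat flow. Building on this idea and on the small energy theorem of Krieger-Tataru \cite{KT}, Oh and Tataru \cite{OT1,OT2,OT3,OT4} proved the threshold conjecture on $\R^{1+4}$, together with a dichotomy: a solution which does not scatter must bubble off a soliton.

The dichotomy exhibits one soliton along one sequence of times, and leaves the rest of the energy unaccounted for. The \emph{soliton resolution conjecture} predicts that the rest consists only of further solitons and of radiation. We prove this, for almost all large times, for global solutions with compactly supported initial curvature.

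\subsection{The Yang-Mills equations on $\R^{1+4}$}
Let $G$ be a compact, connected, non-abelian matrix group, with Lie algebra $\g$ and a bi-invariant inner product $\brk{\cdot,\cdot}$. The Minkowski metric $\mathbf{m}$ has signature $(-++++)$. A $\g$-valued 1-form $A$ defines a covariant derivative $\D_\mu=\rd_\mu+[A_\mu,\cdot]$ and a curvature $F=F[A]$, with $F_{\mu\nu}=\rd_\mu A_\nu-\rd_\nu A_\mu+[A_\mu,A_\nu]$. The Yang-Mills equations are
\begin{equation}\label{eq:YM}\tag{YM}
\D^\mu F_{\mu\nu}=0 .
\end{equation}
An \emph{initial data set} is a pair $(a_i,e_i)=(A_i,F_{0i})$ on a time slice which obeys the Gauss equation $\D^ie_i=0$. With $|F|^2=\sum_{\mu<\nu}|F_{\mu\nu}|^2$, the \emph{energy} and the \emph{characteristic number}
\[
\E=\int_{\{t\}\times\R^4}|F|^2\,dx,\qquad \ch=\int_{\{t\}\times\R^4}\brk{F\wedge F}
\]
are conserved, and $|\ch|\le\E$.

A \emph{harmonic connection} is a smooth, non-flat, static solution $Q$ with finite energy $m(Q)$. It is an \emph{instanton} if $m(Q)=|\ch(Q)|$. For $|v|<1$ let $U_v=(1-|v|^2)^{-1/2}(\rd_t+v\cdot\nabla)$. The \emph{soliton} $Q_v$ is the pullback of $Q$ under the orthogonal projection $\R^{1+4}\to U_v^\perp\simeq\R^4$. It travels with velocity $v$ and has energy $m(Q)(1-|v|^2)^{-1/2}$.

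We use the word \emph{scatters} in the sense of \cite{OT4}: for large $T$, the solution has a caloric gauge representative on $[T,\infty)$ with finite $S^1$ norm. That norm controls, among others, the Strichartz norms.

\subsection{Statement of the Main Theorem}
\begin{definition}
A \emph{localized solution} is a smooth solution to \eqref{eq:YM} on $[1,\infty)\times\R^4$ such that $F(1,\cdot)$ has compact support in $\{|x|<1\}$.
\end{definition}
Every smooth forward global solution with compactly supported initial curvature takes this form after a translation and a scaling. The energy in $\{|x|\ge t-R\}$ is non-increasing in $t$, so we may define the \emph{radiated energy} $\E_{\rad}$ by
\[
\E_{\out}(R)=\lim_{t\to\infty}\int_{|x|\ge t-R}|F(t)|^2\,dx,\qquad \E_{\rad}=\lim_{R\to\infty}\E_{\out}(R).
\]
This is the energy which reaches null infinity at a finite retarded time.

\begin{MainTheorem}[Soliton resolution]
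Let $A$ be a localized solution. There is a set $\cT\subset[1,\infty)$ with $\int_{[1,\infty)\setminus\cT}dt/t<\infty$ such that every sequence $t_n\to\infty$ in $\cT$ has a subsequence as follows. There exist an integer $J\ge0$ and, for $1\le j\le J$, harmonic connections $Q_j$, velocities $|v_j|<1$, points $x_{j,n}$, scales $\lambda_{j,n}$ and measurable maps $O_{j,n}:\R^4\to G$ such that, with
\[
F_n^{\sol}(x)=\sum_{j=1}^J\lambda_{j,n}^{-2}\,\Ad(O_{j,n}(x))\,F[(Q_j)_{v_j}]\Big(0,\frac{x-x_{j,n}}{\lambda_{j,n}}\Big),
\]
the following statements hold.
\begin{enumerate}
\item {\bf (Parameters)} We have $x_{j,n}/t_n\to v_j$, $\lambda_{j,n}/t_n\to0$, and
\begin{equation}\label{eq:orth}
\frac{\lambda_{i,n}}{\lambda_{j,n}}+\frac{\lambda_{j,n}}{\lambda_{i,n}}+\frac{|x_{i,n}-x_{j,n}|}{\lambda_{i,n}+\lambda_{j,n}}\to\infty\qquad(i\ne j).
\end{equation}
Away from finitely many points, the spatial connections $\lambda_{j,n}A(t_n,x_{j,n}+\lambda_{j,n}\,\cdot)$ converge to that of $(Q_j)_{v_j}$ at $t=0$, locally in $H^1$ and modulo gauge.
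\item {\bf (Decomposition)} For every sequence $R_n\to\infty$,
\[
\nrm{F(t_n)-F_n^{\sol}}_{L^2(|x|\le t_n-R_n)}\to0 .
\]
\item {\bf (Energy identity)}
\[
\E=\E_{\rad}+\sum_{j=1}^J\frac{m(Q_j)}{\sqrt{1-|v_j|^2}} .
\]
\item {\bf (Radiation)} For every $\eta>0$ there are a scattering solution $A^\eta$, depending only on $A$ and $\eta$, and measurable maps $O_{0,n}:\R^4\to G$ such that
\[
\limsup_{n\to\infty}\nrm{F(t_n)-\Ad(O_{0,n})F[A^\eta](t_n)-F_n^{\sol}}_{L^2(\R^4)}\le\eta .
\]
The solution $A^\eta$ is gauge equivalent to $A$ in a region $\{t\ge T,\ |x|\ge t-R\}$.
\end{enumerate}
\end{MainTheorem}

Part of this picture holds with no exceptional times. Define
\[
\E_*=\inf\{m(Q)-\ch(Q):\ Q\text{ harmonic},\ m(Q)>\ch(Q)\},
\]
and let $E_{GS}$ be the least energy of a harmonic connection. For $G=\mathrm{SU}(2)$, Gursky-Kelleher-Streets \cite{GKS} proved that a harmonic connection which is not an instanton has $m(Q)\ge|\ch(Q)|+2E_{GS}$. Hence $\E_*=2E_{GS}$ for this group.

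\begin{theorem}[Statements for all times]\label{thm:all}
Let $A$ be a localized solution.
\begin{enumerate}
\item There is $\gamma_1=\gamma_1(\E)<1$ such that, for every function $R(t)\to\infty$,
\[
\int_{|x|\le\gamma_1t}|F(t)|^2dx\to\E-\E_{\rad},\qquad\int_{\gamma_1t\le|x|\le t-R(t)}|F(t)|^2dx\to0\qquad(t\to\infty).
\]
\item If $\E<|\ch|+\E_*$, then the Main Theorem holds with $\cT=[1,\infty)$, and all the $Q_j$ are instantons of the same orientation.
\end{enumerate}
\end{theorem}

For $\mathrm{SU}(2)$ and $\ch=0$, the hypothesis of Part (2) is that of the threshold theorem \cite{OT4}. Part (2) describes the global solutions in the corresponding energy range of every topological class.

For \eqref{eq:YM}, soliton resolution has been established under equivariance, by Jia-Kenig \cite{JK} along a sequence of times and by Jendrej-Lawrie \cite{JL} for all times. Global non-scattering equivariant solutions were constructed by Pillai \cite{Pil}. Without symmetry, Duyckaerts-Jia-Kenig-Merle \cite{DJKM1} proved sequential resolution for the focusing energy critical wave equation. For wave maps into spheres, Grinis \cite{Gr} extended the work of Sterbenz-Tataru \cite{ST} to a decomposition of the energy in the time-like part of the light cone, which leaves open the possibility of energy concentrating near the cone itself. That possibility was excluded in \cite{DJKM2} for wave maps blowing up with energy slightly above the ground state. The plan of first decomposing the time-like energy, and then showing that outgoing energy stays near the cone, comes from these works. The estimates in \cite{DJKM1,DJKM2} for the second step compare the solution with a free wave. Ours is of a different nature, and holds at any energy.

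Let us also say what is not proved. We do not treat finite time blow-up. We do not remove the exceptional times when $\E\ge|\ch|+\E_*$, nor do we pass to the limit $\eta\to0$ in Part (4) of the Main Theorem. The solitons may depend on the subsequence; for the focusing wave equation such a dependence does occur \cite{CHS}. Finally, compact support is essential to our argument. It is a dense condition, as one sees by running the construction of Appendix \ref{sec:excise} outwards.

\subsection{Overview of the arguments}
\pfstep{1. The solution is almost self-similar at most times} Let $\tau=\frac12\log(t^2-|x|^2)$. On the hyperboloids $\{\tau=\mathrm{const}\}\simeq\HH^4$, \eqref{eq:YM} is a damped wave equation, and the damping makes its electric field $E$ square integrable in time. We show that $E$ controls, in a time averaged sense, the gradient of the static Yang-Mills functional. The proof uses local Coulomb gauges, as in Klainerman-Machedon \cite{KM}, on a covering adapted to the concentration scale. A Hardy inequality adds up the local estimates with no loss in the number of scales.

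\pfstep{2. Bubbling} At the times so obtained the connections form a Palais-Smale sequence, and all the energy in $\{|x|\le\gamma t\}$, $\gamma<1$, goes into bubbles. This step is a local version of the compactness theory of Taubes \cite{Tau}, and we include a proof.

\pfstep{3. No energy is left between the solitons and the wave zone} It remains to exclude energy in the region $1\ll t-|x|\ll t$. We cut the solitons out of the data at a late time. What is left may have large energy, but it is outgoing, and therefore has \emph{small} energy on hyperboloids. This allows us to put it in the Coulomb gauge on $\HH^4$.

The spectrum of the Laplacian on coclosed 1-forms on $\HH^4$ begins at $1/4$ (see \cite{Don}), and this is exactly the value at which the equation is critically damped. A modified energy then decays like $e^{-\tau}$. That is precisely the rate needed to conclude that the Minkowski energy stays near the light cone for all later times. There is no room in the linear part of this argument, but the cubic errors are integrable.

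\subsection{Outline of the paper}
Sections \ref{sec:not} and \ref{sec:prelim} contain notation and the results we quote. In Section \ref{sec:red} we reduce the Main Theorem and Theorem \ref{thm:all} to Theorems \ref{thm:times}, \ref{thm:bubble} and \ref{thm:conf}, which correspond to the three points above. These are proved in Sections \ref{sec:times}, \ref{sec:bubble} and \ref{sec:conf}. Appendix \ref{sec:gauge} constructs the gauges, and Appendix \ref{sec:excise} carries out the excision.

\section{Notations and Conventions}\label{sec:not}
We write $\B(y,r)$ for a Euclidean ball in $\R^4$, and $\B_\gamma=\B(0,\gamma)$, $\B=\B_1$. For a connection $a$ we write $F_a=da+\frac12[a\wedge a]$ and $d_a\varphi=d\varphi+[a\wedge\varphi]$. A map $O$ into $G$ acts by $O\cdot a=OaO^{-1}-dO\,O^{-1}$. The symbol $\iota$ denotes contraction, and a superscript $\top$ denotes the part of a form which is tangential to the spheres centered at the origin.

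An unlabeled norm is an $L^2$ norm. Norms are Euclidean unless a metric is specified, except in Section \ref{sec:conf} and \S\ref{subsec:gaugeH}, where they are those of $\HH^4$. Implicit constants in Section \ref{sec:conf} and \S\ref{subsec:gaugeH} depend only on $G$. In Sections \ref{sec:red}--\ref{sec:bubble} they may also depend on the solution and on radii $\gamma<\gamma'<1$, but not on $n$. There are two small parameters, $\eps_0=\eps_0(G,\gamma')$ and $\eps_1=\eps_1(G)$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Energy inequalities}
The tensor
\[
T_{\mu\nu}=2\brk{F_{\mu}{}^{\lambda},F_{\nu\lambda}}-\tfrac12\mathbf{m}_{\mu\nu}\brk{F_{\kappa\lambda},F^{\kappa\lambda}}
\]
is divergence free, $T(\rd_t,\rd_t)=|F|^2$, and $T(Y,Y')\ge0$ for future causal $Y,Y'$. In particular
\begin{equation}\label{eq:speed}
\int_{\B(x,r)}|F(t')|^2\le\int_{\B(x,r+|t-t'|)}|F(t)|^2 ,
\end{equation}
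and the curvature of a localized solution is supported in $\{t-|x|\ge\delta_0\}$ for some $\delta_0>0$.

Inside the light cone write $(t,x)=\rho(\cosh s,\omega\sinh s)$ with $\omega\in\Sph^3$. Let $S=t\rd_t+x\cdot\nabla$ and $X=S/\rho$. Since $\nabla X=\rho^{-1}(\mathbf{m}+X\otimes X)$, we have $\nabla^\mu(T_{\mu\nu}X^\nu)=2\rho^{-1}|\iota_XF|^2$. This gives the monotonicity formula of \cite{ST,OT4}:
\begin{equation}\label{eq:mono}
M(t)+2\int_1^t\!\!\int\frac{|\iota_XF|^2}{\rho}\,dx\,dt'=M(1),\qquad M(t):=\int T(X,\rd_t)(t,x)\,dx .
\end{equation}
With $L=\rd_t+\rd_r$ and $\underline L=\rd_t-\rd_r$, we have $e^{2s}=\frac{t+r}{t-r}$ and
\begin{equation}\label{eq:null}
\begin{gathered}
T(X,\rd_t)=\tfrac12e^sT(L,\rd_t)+\tfrac12e^{-s}T(\underline L,\rd_t),\\
|F^\top|^2\le T(L,\rd_t),\qquad 0\le T(\underline L,\rd_t)\le2|F|^2 .
\end{gathered}
\end{equation}

For a soliton $Q_v$, the tensor $T$ is the sum of $|F_Q|^2U_v\otimes U_v$ and a divergence free, integrable tensor on $U_v^\perp$. The latter has integral zero. Hence, for a constant future unit time-like vector $Y$,
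\begin{equation}\label{eq:mass}
\int T(Y,\rd_t)\,dx=-m(Q)\,\mathbf{m}(Y,U_v)\ge m(Q),\quad\text{with equality if }Y=U_v .
\end{equation}

\subsection{Hyperboloidal and self-similar coordinates}
Let $\tau=\log\rho$, $\sigma=\log t$ and $y=x/t$. The Minkowski metric is $e^{2\tau}(-d\tau^2+g)$, where
\[
g=\frac{|dy|^2}{1-|y|^2}+\frac{(y\cdot dy)^2}{(1-|y|^2)^2}=ds^2+\sinh^2\!s\,d\omega^2
\]
is the Klein metric of $\HH^4$ on $\B$. Let $\Sigma_\tau$ be the hyperboloid $\{\rho=e^\tau\}$. In the coordinates $(\tau,y)$ write $F=d\tau\wedge E+\hB$. The action is $\int e^\tau(|\hB|_g^2-|E|_g^2)\,d\mathrm{vol}_g\,d\tau$, so \eqref{eq:YM} and the Bianchi identity become
\begin{equation}\label{eq:milne}
\D_\tau E+E+d_A^*\hB=0,\qquad d_A^*E=0,\qquad \D_\tau\hB=d_AE .
\end{equation}
If $\nu$ is the unit radial vector of $\Sigma_\tau$, then $\rd_t=\cosh s\,X-\sinh s\,\nu$ and
\begin{equation}\label{eq:dens}
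\rho^4\,T(X,\rd_t)=\cosh s\,(|E|_g^2+|\hB|_g^2)-2\sinh s\,\brk{E,\iota_{\rd_s}\hB}_g .
\end{equation}

In the coordinates $(\sigma,y)$ we have $F=d\sigma\wedge E+B$, with the same $E=\iota_SF$. Explicitly,
\begin{equation}\label{eq:EB}
B_{ij}=t^2F_{ij},\qquad E_i=t^2(F_{0i}+y^jF_{ji}).
\end{equation}
Thus $\nrm{(E,B)(\sigma)}^2_{L^2(\B)}\lesssim\E$. Since $|\iota_XF|^2=\rho^{-4}|E|_g^2$, formula \eqref{eq:mono} gives
\begin{equation}\label{eq:diss}
\int_0^\infty\nrm{E(\sigma)}_{L^2(\B_\gamma)}^2\,d\sigma<\infty\qquad\text{for every }\gamma<1 .
\end{equation}

For a connection $a$ on $\Omega\subset\B$ define the gradient of the static energy, and its norm, by
\begin{gather*}
\cG_a(\varphi)=\int\brk{F_a,d_a\varphi}_g\,d\mathrm{vol}_g=\int\sg(F_a,d_a\varphi)\,dy,\\
\nrm{\cG_a}_\Omega=\sup\{\cG_a(\varphi):\varphi\in C_c^\infty(\Omega),\ \nrm{\D_y\varphi}\le1\}.
\end{gather*}
Here $\sg(y)$ is a positive definite form on 2-forms which depends only on the conformal class of $g(y)$. The norm is gauge invariant. It is also invariant under $y=y_0+rz$, if $\sg$ is replaced by $\sg(y_0+rz)$. For disjoint open sets $\Omega_i\subset\Omega$, adding test forms shows that
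\begin{equation}\label{eq:add}
\textstyle\sum_i\nrm{\cG_a}_{\Omega_i}^2\le\nrm{\cG_a}_\Omega^2 .
\end{equation}

Write $\cG(\sigma)$ for $\cG_a$ when $a$ is the spatial connection on the slice $\{t=e^\sigma\}$. We have $\tau=\sigma+f(y)$ with $f=\frac12\log(1-|y|^2)$. So $\hB=B-df\wedge E$, and $\D_i$ at fixed $\tau$ equals $\D_i-\rd_if\,\D_\sigma$ at fixed $\sigma$. Using $\D_\sigma B=d_AE$, the first equation of \eqref{eq:milne} becomes
\[
d_A^*B=d_A^*(df\wedge E)-\iota_{\nabla f}(d_AE-df\wedge\D_\sigma E)-\D_\sigma E-E .
\]
The right-hand side is linear in $E$ and its first covariant derivatives. Integrating by parts, we get for $\varphi\in C_c^\infty((0,\infty)\times\B_{\gamma'})$
\begin{equation}\label{eq:weak}
\Big|\int\cG(\sigma)(\varphi(\sigma))\,d\sigma\Big|\lesssim\iint|E|\,(|\D_{\sigma,y}\varphi|+|\varphi|)\,dy\,d\sigma .
\end{equation}

\subsection{Elliptic theory}
We use the following results of Uhlenbeck \cite{U1,U2}.
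\begin{itemize}
\item[(U1)] A smooth connection on $\overline{\B}$ with $\nrm{F_a}$ small has a smooth gauge in which $\dv a=0$, the normal component of $a$ vanishes on $\rd\B$, and $\nrm{a}_{H^1}\lesssim\nrm{F_a}$.
\item[(U2)] If $\dv a=0$, $\nrm{a}_{H^1(\B)}$ is small and $\cG_a=0$, then $a$ is smooth in $\B$. A smooth Euclidean Yang-Mills connection with small energy in $\B(y,r)$ obeys $|F_a(y)|\lesssim r^{-2}\nrm{F_a}_{L^2(\B(y,r))}$. In particular $m(Q)\ge m_0>0$ for all harmonic $Q$.
\item[(U3)] A finite energy Yang-Mills connection on a punctured Euclidean ball extends smoothly across the puncture, after a change of gauge.
\item[(U4)] A sequence of connections on $\Sph^3$ with curvature bounded in $L^2$ has a subsequence converging weakly in $H^1$, after $H^2$ gauge transforms.
\end{itemize}
The static equation is conformally invariant, so (U2) and (U3) apply to $g$ as well. We also need the convexity of the energy near the trivial connection.

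\begin{lemma}\label{lem:convex}
Let $\sg$ be bounded and uniformly positive on $\B$. Let $a,a'$ be divergence free with $H^1(\B)$ norms $O(\eps_0)$, and put $w=a-a'$. If $\eps_0$ is small, then for $\vartheta\in C_c^\infty(\B)$ and $\varphi\in C_c^\infty(\B_{1/2})$,
\begin{gather}
c\nrm{\nabla(\vartheta w)}^2\le(\cG_a-\cG_{a'})(\vartheta^2w)+C_\vartheta\nrm{w}^2,\label{eq:convex}\\
|(\cG_a-\cG_{a'})(\varphi)|\lesssim\nrm{w}_{H^1(\B_{1/2})}\nrm{\nabla\varphi}.\label{eq:lip}
\end{gather}
\end{lemma}
\begin{proof}
We have $F_a-F_{a'}=dw+\frac12[(a+a')\wedge w]$ and
\[
(\cG_a-\cG_{a'})(\varphi)=\int\sg(F_a-F_{a'},d_a\varphi)+\sg(F_{a'},[w\wedge\varphi])\,dy .
\]
Now \eqref{eq:lip} follows from $H^1\subset L^4$. For $\varphi=\vartheta^2w$, the right-hand side equals $\int\sg(d(\vartheta w),d(\vartheta w))\,dy$ up to an error
\[
O(\eps_0\nrm{\nabla(\vartheta w)}^2)+O_\vartheta(\nrm{w}\nrm{\nabla(\vartheta w)}+\nrm{w}^2).
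\]
Since $\dv w=0$, we have $\nrm{\nabla(\vartheta w)}^2=\nrm{d(\vartheta w)}^2+\nrm{\nabla\vartheta\cdot w}^2$, and \eqref{eq:convex} follows.
\end{proof}

\subsection{The dichotomy theorem}
The next result is the only place where dispersive estimates, and the caloric gauge, enter.
\begin{theorem}[Oh-Tataru \cite{OT3,OT4}]\label{thm:OT}
A smooth finite energy initial data set has a unique maximal solution in the temporal gauge. It is smooth and obeys finite speed of propagation. Either it is global forward in time and scatters, or there are points $(t_n,x_n)$, scales $r_n$ and a soliton $Q_v$ such that, after gauge transforms,
\[
r_nA(t_n+r_nt,x_n+r_nx)\to Q_v\quad\text{in }H^1_{\loc}([-\tfrac12,\tfrac12]\times\R^4).
\]
In the second case, either $(t_n,x_n)$ converges and $r_n\to0$, or $t_n\to\infty$, $x_n/t_n\to v$ and $r_n/t_n\to0$.
\end{theorem}

\section{Reduction of the Main Theorem to Theorems \ref{thm:times}--\ref{thm:conf}}\label{sec:red}
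\subsection{Statement of the intermediate results}
Let $A$ be a localized solution.
\begin{definition}
A sequence $t_n=e^{\sigma_n}\to\infty$ is \emph{quasi-static} if, for every $\gamma<1$,
\[
\nrm{E(\sigma_n)}_{L^2(\B_\gamma)}+\nrm{\cG(\sigma_n)}_{\B_\gamma}\to0 .
\]
\end{definition}

\begin{theorem}[Quasi-static times]\label{thm:times}
There is a set $\cT$ with $\int_{[1,\infty)\setminus\cT}dt/t<\infty$ such that every sequence $t_n\to\infty$ in $\cT$ is quasi-static.
\end{theorem}

\begin{theorem}[Decomposition in the time-like region]\label{thm:bubble}
There is $\gamma_0=\gamma_0(\E)\in(\frac12,1)$ such that every quasi-static sequence has a subsequence for which Part (1) of the Main Theorem holds, with $|v_j|<\gamma_0$, and
\[
\nrm{F(t_n)-F_n^{\sol}}_{L^2(|x|\le\gamma t_n)}\to0\qquad\text{for every }\gamma<1 .
\]
\end{theorem}

The third theorem concerns a different solution. Its constants do not depend on the energy.
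\begin{theorem}[Confinement near the light cone]\label{thm:conf}
There is $\eps_1>0$ with the following property. Consider a smooth initial data set at $t=1$ whose curvature has compact support in $\{|x|<1\}$, with $M(1)\le\eps_1$. Then the solution is global and smooth for $t\ge1$, it scatters, and
\begin{equation}\label{eq:conf}
\sup_{t\ge1}\int_{|x|\le t-u_0}|F(t)|^2\,dx\le\frac{C\,M(1)}{u_0}\qquad\text{for every }u_0>0 .
\end{equation}
\end{theorem}

To apply it we must remove the solitons while preserving the Gauss equation. The following lemma, in the spirit of the initial data surgery of \cite{OT3}, is proved in Appendix \ref{sec:excise}.
\begin{lemma}[Excision]\label{lem:excise}
Let $(a_n,e_n)$ be smooth initial data sets on $\R^4$ with curvatures $F_n$. Suppose that $\int_{|x|=r_n}|F_n|^2\to0$ for some $r_n\in[\frac12,1]$. Then there are smooth initial data sets which are gauge equivalent to $(a_n,e_n)$ on $\{|x|\ge r_n\}$ and whose energy in $\{|x|\le r_n\}$ tends to zero.
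\end{lemma}

\subsection{Reduction of the Main Theorem}
\begin{proof}[Proof of the Main Theorem and of Theorem \ref{thm:all}(1)]
Take $\cT$ from Theorem \ref{thm:times}. We prove the conclusions for an arbitrary quasi-static sequence $t_n$. Pass to the subsequence given by Theorem \ref{thm:bubble}, and put $\gamma_1=(1+\gamma_0)/2$ and $\E_{\sol}=\sum_jm(Q_j)(1-|v_j|^2)^{-1/2}$. By \eqref{eq:orth}, the product of the absolute values of two different summands of $F_n^{\sol}$ tends to zero in $L^1$. Therefore
\begin{equation}\label{eq:inside}
\int_{|x|\le\gamma t_n}|F(t_n)|^2\,dx\to\E_{\sol}\qquad\text{for every }\gamma\in[\gamma_0,1).
\end{equation}

\pfstep{Step 1: Removing the solitons}
Rescale so that $t_n$ becomes $1$. By \eqref{eq:inside}, there are radii $r_n\in[\gamma_0,\gamma_1]$ to which Lemma \ref{lem:excise} applies. The new data have curvature compactly supported in $\{|x|<1\}$. Their energy tends to $\E-\E_{\sol}$, and their energy in $\{|x|\le\gamma\}$ tends to zero for each $\gamma<1$.

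\pfstep{Step 2: The new data are outgoing}
For $0<\delta<\frac1{4}$, let $X_\delta$ and $s_\delta$ be defined as $X$ and $s$, but with the vertex of the cone at $(-\delta,0)$. Let $M_{n,\delta}=\int T(X_\delta,\rd_t)\,dx$ for the new data. The region $|x|\le1-\delta^2$ contributes $o(1)$ as $n\to\infty$. On $1-\delta^2\le|x|<1$ and for large $n$, the new data agree with the old ones, and
\[
e^{s}\ge\delta^{-1},\qquad e^{s_\delta}\le(3/\delta)^{1/2}\le(3\delta)^{1/2}e^s,\qquad e^{-s_\delta}\le(2\delta)^{1/2}.
\]
By \eqref{eq:null}, \eqref{eq:mono} and the scale invariance of $M$,
\[
\limsup_{n\to\infty}M_{n,\delta}\le(3\delta)^{1/2}M(1)+(2\delta)^{1/2}\E .
\]
So $M_{n,\delta_n}\to0$ for some sequence $\delta_n\to0$.

\pfstep{Step 3: The energy identity}
Apply Theorem \ref{thm:conf} in the coordinates $(t+\delta_n,x)/(1+\delta_n)$, with $u_0=(1-\gamma_1)/2$, and undo the scalings. Put $\ell_n=(1-\gamma_1)t_n$. We obtain scattering solutions $A^{(n)}$ on $[t_n,\infty)$, with energy $\E-\E_{\sol}+o(1)$, such that
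\begin{equation}\label{eq:etan}
\eta_n:=\sup_{t\ge t_n}\int_{|x|\le t-\ell_n}|F[A^{(n)}](t)|^2\,dx\to0 .
\end{equation}
By finite speed of propagation, $A^{(n)}$ is gauge equivalent to $A$ on $\{t\ge t_n,\ |x|\ge t-\ell_n\}$. Hence $\E_{\out}(\ell_n)=\E-\E_{\sol}+o(1)$. Letting $n\to\infty$ gives $\E_{\rad}=\E-\E_{\sol}$, which is Part (3).

\pfstep{Step 4: Proof of Theorem \ref{thm:all}(1)}
Let $t_n'\to\infty$ be arbitrary. Since the complement of $\cT$ has finite logarithmic measure, there are $t_n\in\cT$ with $t_n/t_n'\to1$. By \eqref{eq:speed}, \eqref{eq:inside} and Step 3, along a subsequence,
\[
\liminf_{n\to\infty}\int_{|x|\le\gamma_1t_n'}|F(t_n')|^2\,dx\ge\E-\E_{\rad}.
\]
The energy in $\{|x|\ge t_n'-R\}$ is at least $\E_{\out}(R)$ for each fixed $R$, and $\E_{\out}(R)\to\E_{\rad}$. As the total energy is $\E$, both limits in Theorem \ref{thm:all}(1) follow.

\pfstep{Step 5: Conclusion}
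Part (2) follows from Theorems \ref{thm:bubble} and \ref{thm:all}(1), because $F_n^{\sol}\to0$ in $L^2(|x|\ge\gamma_1t_n)$.

For Part (4), fix once and for all one sequence $A^{(N)}$ as in Step 3, and put $A^\eta=A^{(N)}$ and $R=\ell_N$ for a large $N$. Now let $t_n$ be any sequence as in Theorem \ref{thm:bubble}. On $\{|x|\ge t_n-R\}$ let $O_{0,n}$ be the gauge transform taking $A^\eta$ to $A$, and elsewhere let it be the identity. By \eqref{eq:etan} and Theorem \ref{thm:all}(1), the upper limit in Part (4) is at most $\eta_N^{1/2}+(\E_{\rad}-\E_{\out}(\ell_N))^{1/2}$. This is less than $\eta$ if $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}(2)]
After a reflection we may assume $\ch\ge0$. Write $\brk{F\wedge F}=k\,dx$ on time slices. Let $t_n'\to\infty$ be arbitrary, choose $t_n\in\cT$ with $t_n/t'_n\to1$, and pass to a subsequence as in Theorem \ref{thm:bubble}.

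We have $|k|\lesssim|F||F^\top|$. By \eqref{eq:mono} and \eqref{eq:null}, the integral of $|k|$ over $\{|x|\ge\gamma t\}$ therefore tends to zero as $\gamma\to1$, uniformly in $t$. Hence $\ch=\sum_j\ch(Q_j)$, and
\[
\textstyle\sum_j\big(m(Q_j)-\ch(Q_j)\big)\le\E-\ch<\E_* .
\]
Each term is non-negative, so $m(Q_j)=\ch(Q_j)$ for all $j$.

Let $\gamma\in(\gamma_0,1)$, and let $0\le\vartheta\in C_c^\infty(\B)$ equal $1$ on $\B_\gamma$. Put
\[
N(t)=\int\vartheta(x/t)\big(T(X,\rd_t)-k\big)\,dx .
\]
By Theorem \ref{thm:bubble} and \eqref{eq:mass}, $N(t_n)\to\sum_j(m(Q_j)-\ch(Q_j))=0$. The form $\brk{F\wedge F}$ is closed and $|\nabla^\mu(T_{\mu\nu}X^\nu)|\lesssim|F|^2/t$ on the support of $\vartheta(x/t)$. So $|N'(t)|\lesssim\E/t$, and $N(t_n')\to0$ as well.

Let $\hB^-=\frac12(\hB-*_g\hB)$. Evaluating $\brk{F\wedge F}$ on a time slice gives
\[
\rho^4k=\cosh s\,\brk{\hB,*_g\hB}_g-2\sinh s\,\brk{E,\iota_{\rd_s}{*_g}\hB}_g .
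\]
By \eqref{eq:dens} and $|\iota_{\rd_s}\hB^-|_g^2=\frac12|\hB^-|_g^2$,
\begin{align*}
\rho^4\big(T(X,\rd_t)-k\big)&=\cosh s\,(|E|_g^2+2|\hB^-|_g^2)-4\sinh s\,\brk{E,\iota_{\rd_s}\hB^-}_g\\
&\ge e^{-s}(|E|_g^2+2|\hB^-|_g^2).
\end{align*}
Thus $E$ and $B^-$ tend to zero in $L^2(\B_\gamma)$ at the times $t_n'$. By the Bianchi identity, $\cG_a(\varphi)=2\int\brk{F_a^-,d_a\varphi}_g\,d\mathrm{vol}_g$. So a subsequence of $t_n'$ is quasi-static, and the previous proof applies to it. The argument above shows that its solitons are again instantons with $\ch(Q_j)>0$.
\end{proof}

\section{Proof of Theorem \ref{thm:times}: Quasi-static times}\label{sec:times}
Fix $\gamma<\gamma'<1$. We will show that
\begin{equation}\label{eq:PS}
\int_1^\infty\nrm{\cG(\sigma)}_{\B_\gamma}^2\,d\sigma\lesssim\int_0^\infty\nrm{E(\sigma)}^2_{L^2(\B_{\gamma'})}\,d\sigma .
\end{equation}
For $z=(\sigma,y)$ let $Z(z,r)=[\sigma-r,\sigma+r]\times\overline{\B(y,r)}$. We call this cylinder \emph{small} if the $L^2$ norm of $(E,B)$ on each of its time slices is at most $\eps_0$.

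\begin{lemma}\label{lem:local}
If $Z=Z((\sigma_0,y_0),r)\subset(0,\infty)\times\B_{\gamma'}$ is small, then
\[
\int_{|\sigma-\sigma_0|\le r/2}\nrm{\cG(\sigma)}^2_{\B(y_0,r/2)}\,d\sigma\lesssim\nrm{E}^2_{L^2(Z)} .
\]
\end{lemma}
\begin{proof}
Rescale $Z$ to $[-1,1]\times\overline\B$. As $r<1$, \eqref{eq:weak} persists with the same constant. Use the gauge of Lemma \ref{lem:gaugeB}, in which the spatial connection $a(\sigma)$ is divergence free and
\[
\nrm{a(\sigma)}_{H^1}\lesssim\eps_0,\qquad\nrm{A_\sigma(\sigma)}_{H^1}+\nrm{\rd_\sigma a(\sigma)}\lesssim\nrm{E(\sigma)} .
\]
Let $\zeta(\sigma)$ and $\vartheta(y)$ be cutoffs supported in $(-1,1)$ and $\B$, equal to $1$ on $[-\frac12,\frac12]$ and $\B_{1/2}$. Put
\[
\bar a=\frac{\int\zeta^2a\,d\sigma}{\int\zeta^2\,d\sigma},\qquad w=a-\bar a,\qquad\kappa=\nrm{E}_{L^2(Z)},\qquad K=\nrm{\zeta\nabla(\vartheta w)}_{L^2(Z)} .
\]
The Poincar\'e inequality in $\sigma$ gives $\nrm{w}_{L^2(Z)}\lesssim\kappa$. For $\varphi=\zeta^2\vartheta^2w$ we have $\nrm{\D_y\varphi}_{L^2(Z)}\lesssim K+\kappa$ and
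\[
\nrm{\D_\sigma\varphi}_{L^2(Z)}\lesssim\nrm{w}_{L^2(Z)}+\nrm{\rd_\sigma a}_{L^2(Z)}+\nrm{A_\sigma}_{L^2L^4}\nrm{w}_{L^\infty L^4}\lesssim\kappa .
\]
Also $\int\cG_{\bar a}(\varphi)\,d\sigma=0$, because $\int\zeta^2w\,d\sigma=0$. Multiply \eqref{eq:convex} for the pair $a(\sigma),\bar a$ by $\zeta^2$, integrate, and use \eqref{eq:weak}. This gives $K^2\lesssim\kappa(K+\kappa)$, so $K\lesssim\kappa$.

Next, for $\varphi_0\in C_c^\infty(\B_{1/2})$, apply \eqref{eq:weak} to $\zeta^2\varphi_0$. We get $|\int\zeta^2\cG_{a(\sigma)}(\varphi_0)\,d\sigma|\lesssim\kappa\nrm{\nabla\varphi_0}$. By \eqref{eq:lip} and $K\lesssim\kappa$, it follows that $|\cG_{\bar a}(\varphi_0)|\lesssim\kappa\nrm{\nabla\varphi_0}$. Since $\nrm{\nabla\varphi_0}\lesssim\nrm{\D_y\varphi_0}$, a second use of \eqref{eq:lip} gives
\[
\nrm{\cG(\sigma)}_{\B_{1/2}}\lesssim\kappa+\nrm{w(\sigma)}_{H^1(\B_{1/2})} .
\]
Square this and integrate over $|\sigma|\le\frac12$.
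\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:times}]
\pfstep{Step 1: A Hardy inequality for the concentration scale}
Let $r_0=(\gamma'-\gamma)/10$. For $z\in[1,\infty)\times\overline{\B_\gamma}$, let $\lambda(z)$ be the largest $r\le r_0$ for which $Z(z,r)$ is small. The function $\lambda$ is positive, and 1-Lipschitz for the distance $\max(|\sigma-\sigma'|,|y-y'|)$.

Suppose that $\lambda(\sigma,y)\le r<r_0$. Then $(E,B)$ has norm at least $\eps_0$ on some slice of $Z((\sigma,y),r)$. By \eqref{eq:speed} and \eqref{eq:EB}, the ball $\B(ty,4tr)$ carries energy $\gtrsim\eps_0^2$ at time $t=e^\sigma$. By the Vitali lemma, $\{y:\lambda(\sigma,y)\le r\}$ is thus covered by $O(\E/\eps_0^2)$ balls of radius $O(r)$. Hence $1/\lambda(\sigma,\cdot)$ is bounded in $L^{4,\infty}(\B_\gamma)$, uniformly in $\sigma$. The embedding $\dot H^1(\R^4)\subset L^{4,2}$ and Kato's inequality now give
\begin{equation}\label{eq:hardyL}
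\nrm{\varphi/\lambda(\sigma,\cdot)}\lesssim\nrm{\nabla|\varphi|}\le\nrm{\D_y\varphi},\qquad\varphi\in C_c^\infty(\B_\gamma).
\end{equation}

\pfstep{Step 2: Summation}
Choose a maximal family of points $z_i=(\sigma_i,y_i)$ such that the cylinders $Z(z_i,\lambda_i/20)$, $\lambda_i=\lambda(z_i)$, are disjoint. By the Lipschitz property, the cylinders $Z(z_i,\lambda_i/8)$ cover $[1,\infty)\times\overline{\B_\gamma}$. For the same reason the small cylinders $Z_i=Z(z_i,\lambda_i/2)$ have bounded overlap, and $\lambda\sim\lambda_i$ on $Z_i$. Take a partition of unity $\vartheta_i$ subordinate to the cylinders $Z(z_i,\lambda_i/4)$, with $|\nabla\vartheta_i|\lesssim1/\lambda_i$. For fixed $\sigma$, \eqref{eq:hardyL} gives $\sum_i\nrm{\D_y(\vartheta_i\varphi)}^2\lesssim\nrm{\D_y\varphi}^2$. By Cauchy-Schwarz,
\[
\nrm{\cG(\sigma)}_{\B_\gamma}^2\lesssim\sum_{i:\,|\sigma-\sigma_i|\le\lambda_i/4}\nrm{\cG(\sigma)}^2_{\B(y_i,\lambda_i/4)} .
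\]
Integrating in $\sigma$ and applying Lemma \ref{lem:local} to each $Z_i$ proves \eqref{eq:PS}.

\pfstep{Step 3: Choice of $\cT$}
Let $h_k(\sigma)=\nrm{E(\sigma)}^2_{L^2(\B_\gamma)}+\nrm{\cG(\sigma)}^2_{\B_\gamma}$ with $\gamma=1-2^{-k}$. By \eqref{eq:diss} and \eqref{eq:PS}, there are $b_k\uparrow\infty$ with $\int_{b_k}^\infty h_k\le4^{-k}$. Remove from each interval $[b_k,b_{k+1})$ the set where $h_k>2^{-k}$, which has measure at most $2^{-k}$. Let $\cT$ be the image under $t=e^\sigma$ of what remains of $[0,\infty)$.
\end{proof}

\section{Proof of Theorem \ref{thm:bubble}: Decomposition in the time-like region}\label{sec:bubble}
\subsection{Local compactness}
\begin{lemma}\label{lem:compact}
Let $a_n$ be connections on $\B$ in the gauge (U1) with $\nrm{F_{a_n}}\le\eps_0$. Define $\cG_{a_n}$ using uniformly positive forms $\sg_n$ which converge uniformly to a smooth $\sg$. Suppose that $\nrm{F_{a_n}}\lesssim\beta_n$ and $\nrm{\cG_{a_n}}_{\B}=o(\beta_n)$, where either $\beta_n=1$ or $\beta_n\to0$. Then a subsequence of $a_n/\beta_n$ converges in $H^1_{\loc}(\B)$. In the first case the limit is a smooth Yang-Mills connection. In the second case $F_{a_n}/\beta_n$ converges in $L^2_{\loc}$ to a closed and coclosed 2-form.
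\end{lemma}
\begin{proof}
We may replace $\sg_n$ by $\sg$. By Rellich's theorem, we may assume that $a_n/\beta_n$ converges in $L^2$. If $\beta_n=1$, then \eqref{eq:convex} shows that $a_n$ is Cauchy in $H^1_{\loc}$, and the limit is smooth by (U2). If $\beta_n\to0$, then $b_n=a_n/\beta_n$ satisfies $F_{a_n}/\beta_n-db_n\to0$ in $L^2$, and $\int\sg(db_n,d\varphi)=o(1)\nrm{\nabla\varphi}$. We conclude in the same way from the linear version of \eqref{eq:convex}.
\end{proof}

Local limits are patched together as in Sedlacek \cite{Sed}. The transition maps between two Coulomb gauges obey $dO_n=O_na_n-a_n'O_n$. They are thus locally bounded in $W^{1,4}$, and converge almost everywhere along a subsequence. The limits form a cocycle and obey the limiting equation. So they are smooth when $\beta_n=1$, and locally constant when $\beta_n\to0$.

The next lemma is the absence of self-similar solutions, due to Oh-Tataru \cite{OT4}. We give a short proof by logarithmic convexity, in the manner of Agmon-Nirenberg \cite{AN}.

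\begin{lemma}\label{lem:selfsim}
A smooth Yang-Mills connection $a$ on $(\B,g)$ with $\int_\B|F_a|^2dy<\infty$ is flat.
\end{lemma}
\begin{proof}
With $z=\log\tanh(s/2)\in(-\infty,0)$, the metric $g$ is conformal to $dz^2+d\omega^2$. In the gauge $a_z=0$ write $F_a=dz\wedge\beta_1+*\beta_2$, where $\beta_1,\beta_2$ are 1-forms on $\Sph^3$. Let $\mathcal C=*d_{a(z)}$, a symmetric operator on $L^2(\Sph^3)$. The equations are
\[
\rd_za=\beta_1,\qquad\rd_z\beta_1=\mathcal C\beta_2,\qquad\rd_z\beta_2=\mathcal C\beta_1 .
\]
Hence $\nrm{\beta_1}^2-\nrm{\beta_2}^2$ is independent of $z$. It vanishes as $z\to-\infty$, so it is zero.

A direct computation gives $\cosh s\,|\iota_{\rd_s}F_a|_g^2\,d\mathrm{vol}_g=|\iota_{\rd_r}F_a|^2dy$, and $\cosh s\ge1/|z|$. Therefore
\begin{equation}\label{eq:wt}
\int_{-\infty}^0(\nrm{\beta_1}^2+\nrm{\beta_2}^2)\,\frac{dz}{|z|}<\infty .
\end{equation}
By (U2) on balls of radius $|z|/2$, it follows that $\nrm{\beta_1(z)}_{L^\infty}\lesssim|z|^{-3/2}$ near $z=0$.

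Let $\beta=\beta_1\pm\beta_2$ and $h=\nrm{\beta}^2$. Then $\rd_z\beta=\pm\mathcal C\beta$, so
\[
h'=\pm2\brk{\mathcal C\beta,\beta},\qquad h''=4\nrm{\mathcal C\beta}^2\pm2\brk{*[\beta_1\wedge\beta],\beta} .
\]
By Cauchy-Schwarz, $(\log h)''\ge-C\nrm{\beta_1}_{L^\infty}$ wherever $h>0$. The second primitive of $|z|^{-3/2}$ is bounded near $0$. So if $h(z_0)>0$, then $\log h$ is bounded below on all of $[z_0,0)$, contradicting \eqref{eq:wt}. Thus $h\equiv0$ for both signs.
\end{proof}

\subsection{Extraction of bubbles}
Let $t_n$ be quasi-static. Denote by $a_n,B_n,E_n,\cG_n$ the corresponding objects on $\B$, and let $F_n(y)=t_n^2F(t_n,t_ny)$.

A \emph{frame} is a sequence $(y_n,\mu_n)$ with $y_n\to v\in\B$ and $\mu_n\to0$. Pull back $a_n$ by $z\mapsto y_n+\mu_nz$. Along a subsequence, there are only finitely many points at which an amount $\ge\eps_0^2$ of $|B_n|^2$ concentrates. By Lemma \ref{lem:compact} and (U3), away from these points the connections converge to a finite energy Yang-Mills connection on $\R^4$ for the constant metric $g(v)$.

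The metric $g(v)$ is a multiple of the pullback of the metric of $U_v^\perp$ to $\{t=0\}$. So the limit is either flat or the slice $\{t=0\}$ of a soliton $Q_v$. In the latter case we call the frame a \emph{bubble}. Since $E_n\to0$, \eqref{eq:EB} shows that the electric part of $F_n$ converges to that of $Q_v$ too.

Call two frames \emph{orthogonal} if they satisfy \eqref{eq:orth}. Consider finitely many pairwise orthogonal bubbles $(y_{j,n},\mu_{j,n})$. Remove from each limit space the limits of the centers of the smaller bubbles. Compact subsets of what remains correspond to disjoint regions of $\B$ for large $n$. Hence
\[
\textstyle\sum_jm(Q_j)(1-|v_j|^2)^{-1/2}\le\E .
\]
By (U2), the number of bubbles is at most $\E/m_0$, and $|v_j|<\gamma_0$ for some $\gamma_0(\E)\in(\frac12,1)$. After finitely many extractions we reach a family of $J$ bubbles which is \emph{maximal}: no subsequence has a further bubble orthogonal to all of them. Part (1) of the Main Theorem holds with $x_{j,n}=t_ny_{j,n}$ and $\lambda_{j,n}=t_n\mu_{j,n}$.

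The same compactness argument applies without rescaling. Along any subsequence it yields a Yang-Mills connection on $(\B,g)$ as a limit, away from a locally finite set. By Lemma \ref{lem:selfsim}, this limit is flat.

Let $F_{j,n}(y)=\mu_{j,n}^{-2}F[(Q_j)_{v_j}](0,(y-y_{j,n})/\mu_{j,n})$, and define
\[
\cD_n(y)=\min_{O_1,\dots,O_J\in G}\Big|F_n(y)-\sum_j\Ad(O_j)F_{j,n}(y)\Big| .
\]
Take for $O_{j,n}$ a measurable choice of minimizers. It remains to prove that $\cD_n\to0$ in $L^2(\B_\gamma)$ for each $\gamma\in(\gamma_0,1)$.

\subsection{No energy is lost}
Fix $\gamma<\gamma'<1$, put $d_0=\gamma'-\gamma$, and define the 1-Lipschitz function
\[
d_n(y)=\min\Big(d_0,\ \min_j\big(\mu_{j,n}+|y-y_{j,n}|\big)\Big).
\]
For $k\ge0$, the level set $\Lambda_k=\{y\in\B_\gamma:2^{-k-1}<d_n(y)/d_0\le2^{-k}\}$ is covered by a bounded number of balls $\B(y,d_n(y)/4)$ with $y\in\Lambda_k$.

\pfstep{Step 1: A single level} We claim that
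\begin{equation}\label{eq:level}
\sup_k\nrm{\cD_n}_{L^2(\Lambda_k)}\to0 .
\end{equation}
Let $y_n\in\B_\gamma$ and $r_n=d_n(y_n)$. It suffices to show that $\cD_n\to0$ in $L^2(\B(y_n,r_n/4))$ along a subsequence.

First, no ball of radius $o(r_n)$ centered in $\B(y_n,r_n/2)$ has $\nrm{B_n}\ge\eps_0$. Suppose otherwise. Among the balls $\B(y,r)\subset\B(y_n,\frac34r_n)$ with $\nrm{B_n}\ge\eps_0$, choose one, $\B(y_n^*,r_n^*)$, which minimizes $r/(\frac34r_n-|y-y_n|)$. The minimum tends to zero. By minimality, for large $n$, every ball of radius $r_n^*/2$ centered at distance $O(r_n^*)$ from $y_n^*$ has $\nrm{B_n}<\eps_0$. So the convergence in the frame $(y_n^*,r_n^*)$ is locally strong everywhere, and the limit is not flat. Since $r_n^*/d_n(y_n^*)\to0$, this bubble is orthogonal to the others, which contradicts maximality.

By Lemma \ref{lem:compact}, the rescaled curvatures therefore converge strongly, modulo gauge, on the ball corresponding to $\B(y_n,r_n/4)$. After passing to a subsequence there are three cases.
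\begin{itemize}
\item If $r_n$ is bounded below, the limit is flat by Lemma \ref{lem:selfsim}.
\item If $(y_n,r_n)$ is a frame orthogonal to all the bubbles, the limit is flat by maximality.
\item Otherwise $(y_n,r_n)$ differs from exactly one bubble by a convergent translation and dilation, and the limit is that bubble.
\end{itemize}
In each case the remaining $F_{i,n}$ tend to zero in $L^2(\B(y_n,r_n/4))$. Indeed, either $r_n\ll\mu_{i,n}$, or this ball is at distance $\gg\mu_{i,n}$ from $y_{i,n}$. This proves \eqref{eq:level}.

\pfstep{Step 2: Selection of a level} Suppose that $\nrm{\cD_n}_{L^2(\B_\gamma)}$ is bounded below along a subsequence. Let $\cK_n$ be the set of $k$ at distance more than $N_n$ from $0$ and from every $\log_2(d_0/\mu_{j,n})$. By \eqref{eq:level}, if $N_n\to\infty$ slowly enough, then the levels outside $\cK_n$ contribute $o(1)$ to $\nrm{\cD_n}^2$.

Each $F_{j,n}$ tends to zero in $L^2$ on the union of the levels in $\cK_n$. This is because the union consists of points at distance $\gg\mu_{j,n}$ from $y_{j,n}$ and of a set of measure $o(\mu_{j,n}^4)$. Put $e_k=\nrm{B_n}^2_{L^2(\Lambda_k)}$. As $E_n\to0$, we obtain for some $c_0>0$
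\[
\sum_{k\in\cK_n}e_k\ge c_0,\qquad\sup_{k\in\cK_n}e_k\to0 .
\]

Let $g_k=\nrm{\cG_n}^2_{\Omega_k}$, where $\Omega_k=\{y\in\B_\gamma:2^{-k-2}<d_n(y)/d_0<2^{-k+1}\}$. Applying \eqref{eq:add} to each residue class modulo $3$ gives $\sum_kg_k\to0$. Define
\[
\tilde e_k=\sum_l2^{-|k-l|}e_l,\qquad\tilde g_k=\sum_l2^{-|k-l|}g_l .
\]
Then $\sum\tilde e_k\lesssim1$ and $\sum\tilde g_k\to0$. Choose $c>0$ and $K_n\to\infty$ with $\sum_k(c\tilde e_k+K_n\tilde g_k)<c_0$. There is then $k_n\in\cK_n$ with $e_{k_n}>c\tilde e_{k_n}+K_n\tilde g_{k_n}$. Writing $\beta_n^2=e_{k_n}$, we have $\beta_n\to0$ and
\begin{equation}\label{eq:env}
e_k\lesssim2^{|k-k_n|}\beta_n^2,\qquad g_k\le K_n^{-1}2^{|k-k_n|}\beta_n^2\qquad\text{for all }k .
\end{equation}

\pfstep{Step 3: A linear Liouville theorem} Let $r_n=2^{-k_n}d_0$. Along a subsequence there is an index $j$ with $\mu_{j,n}\ll r_n$ such that $\Lambda_{k_n}\cap\B(y_{j,n},r_n)$ carries at least $\beta_n^2/J$ of $|B_n|^2$. Rescale by the frame $(y_{j,n},r_n)$. Let $P\ni0$ be the set of finite limits of $(y_{i,n}-y_{j,n})/r_n$ over those $i$ with $\mu_{i,n}\ll r_n$. Then $d_n/r_n\to d:=\mathrm{dist}(\cdot,P)$ locally uniformly.

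By \eqref{eq:env}, the second case of Lemma \ref{lem:compact} applies near every point of $\R^4\setminus P$. This set is simply connected, so the local limits of $B_n/\beta_n$ patch to a $\g$-valued 2-form $\phi$ on it. The form $\phi$ is closed and coclosed for $g(v_j)$, and it is nonzero by strong convergence. Moreover $\int_{d\sim2^l}|\phi|^2\lesssim2^{|l|}$ for all $l\in\mathbb Z$.

After a linear change of variables, the components of $\phi$ are harmonic functions. The mean value property gives $|\phi|\lesssim\max(d^{-5/2},d^{-3/2})$. Hence $\phi=\sum_{p\in P}c_p|z-p|^{-2}$ for constant 2-forms $c_p$. The leading singularity of $d\phi=0$ at $p$ gives $\xi\wedge c_p=0$ for every covector $\xi$, so $c_p=0$. Thus $\phi=0$. This contradiction completes the proof of Theorem \ref{thm:bubble}. \qed

\section{Proof of Theorem \ref{thm:conf}: Confinement near the light cone}\label{sec:conf}
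In this section norms and inner products are those of $\HH^4$, and $\iota=\iota_{\rd_s}$. We use the inequalities $\nrm{\xi}_{L^4}\lesssim\nrm{\xi}_{H^1}\lesssim\nrm{d\xi}$ for functions $\xi\in H^1(\HH^4)$. For 1-forms we need the sharp spectral bound, in the following form.

\begin{lemma}\label{lem:hardy}
If $\psi\in H^1(\HH^4)$ is a 1-form with $d^*\psi=0$, then
\[
\brk{\iota\,d\psi,\psi}\le-\tfrac12\nrm{\psi}^2,\qquad\nrm{\psi}_{H^1}\lesssim\nrm{d\psi} .
\]
\end{lemma}
\begin{proof}
Write $\psi=\psi_s\,ds+\psi^\top$. By Cartan's formula, $\iota\,d\psi=\mathcal L_{\rd_s}\psi-d\psi_s$. The volume form is $\sinh^3\!s\,ds\,d\omega$ and $|\psi^\top|_g^2=\sinh^{-2}\!s\,|\psi^\top|^2_{\Sph^3}$. For $\psi\in C_c^\infty$, integration by parts therefore gives
\[
\brk{\iota\,d\psi,\psi}=-\frac12\int\coth s\,\big(|\psi^\top|^2+3|\psi_s|^2\big)\,d\mathrm{vol}_g-\brk{\psi_s,d^*\psi} .
\]
This identity extends to $H^1$ by density, and the first claim follows. In particular $\nrm{\psi}\le2\nrm{d\psi}$. The second claim now follows from the Bochner formula $\nrm{\nabla\psi}^2=\nrm{d\psi}^2+\nrm{d^*\psi}^2+3\nrm{\psi}^2$.
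\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conf}]
Let $\eps=M(1)\le\eps_1<m_0$.

\pfstep{Step 1: Global existence and scattering}
On the maximal interval of existence, $M(t)\le\eps$ by \eqref{eq:mono}. Suppose that the second alternative of Theorem \ref{thm:OT} holds. Then $X(t_n+r_nt,x_n+r_nx)$ converges locally uniformly to a constant unit vector $Y$. If $t_n\to\infty$, this is because $x_n/t_n\to v$ and $r_n/t_n\to0$. If $(t_n,x_n)$ converges, it is because the limit point lies in the closure of the support of $F$, which is inside the open cone.

Along a subsequence the rescaled curvatures converge almost everywhere. By Fatou's lemma and \eqref{eq:mass},
\[
\eps\ge\liminf_{n\to\infty}\int_{-1/2}^{1/2}M(t_n+r_nt)\,dt\ge m(Q)\ge m_0,
\]
a contradiction. So the solution is global and smooth, and it scatters.

\pfstep{Step 2: The Coulomb gauge on hyperboloids}
For $\tau\ge0$, the hyperboloid $\Sigma_\tau$ lies in $\{t\ge1\}$, and the curvature has compact support on it. Let
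\[
\cH(\tau)=\nrm{E}^2+\nrm{\hB}^2=\int_{\Sigma_\tau}T(X,X).
\]
By \eqref{eq:milne}, $\cH'=-2\nrm{E}^2$. Integrating $\nabla^\mu(T_{\mu\nu}X^\nu)\ge0$ between $\{t=1\}$ and $\Sigma_0$ gives $\cH(0)\le\eps$. Lemma \ref{lem:gaugeH} then provides a gauge in which the connection $a(\tau)$ induced on $\Sigma_\tau$ satisfies
\begin{equation}\label{eq:coul}
d^*a=0,\qquad\nrm{a}_{H^1}\lesssim\nrm{\hB},\qquad\nrm{A_\tau}_{H^1}\lesssim\nrm{E},\qquad\rd_\tau a=E+d_aA_\tau .
\end{equation}

\pfstep{Step 3: A modified energy}
Put $W=E+\frac12a$ and
\[
\cQ=\cH+\brk{E,a}=\nrm{W}^2+\nrm{\hB}^2-\tfrac14\nrm{a}^2 .
\]
By bi-invariance, $\brk{\iota\hB,a}=\brk{\iota\,da,a}$. Lemma \ref{lem:hardy} thus gives $\brk{\iota\hB,a}\le-\frac12\nrm{a}^2$, that is, $\nrm{\iota\hB+\frac12a}^2\le\nrm{\iota\hB}^2-\frac14\nrm{a}^2$. Since $|\hB|^2=|\iota\hB|^2+|\hB^\top|^2$, we obtain
\begin{equation}\label{eq:coerc}
\cQ\ge\nrm{W}^2+\nrm{\iota\hB+\tfrac12a}^2+\nrm{\hB^\top}^2 .
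\end{equation}

Next we differentiate. The Gauss equation gives $\brk{E,d_aA_\tau}=0$, and $d_aa=\hB+\frac12[a\wedge a]$. Hence, by \eqref{eq:milne},
\[
\frac{d}{d\tau}\brk{E,a}=\nrm{E}^2-\nrm{\hB}^2-\brk{E,a}-\tfrac12\brk{\hB,[a\wedge a]}-\brk{[A_\tau,E],a} .
\]
The last two terms are $O(\cH^{3/2})$, by \eqref{eq:coul} and $H^1\subset L^4$. Adding $\cH'=-2\nrm{E}^2$, we find
\begin{equation}\label{eq:Q}
\cQ'=-\cQ+O(\cH^{3/2}).
\end{equation}

\pfstep{Step 4: Decay}
The quantity $\cQ$ does not control $\cH$, so we first prove a weaker decay estimate. We have $\brk{a,d_aA_\tau}=0$, by $d^*a=0$ and bi-invariance. So
\[
(\nrm{a}^2)'=2\brk{a,E}=2\brk{a,W}-\nrm{a}^2 .
\]
Let $\cP=\cQ+\frac1{100}\nrm{a}^2$. Then $\cP\sim\cH$, because $\cQ\ge0$, $\cH\le2\cQ+\nrm{a}^2$ and $\nrm{a}\lesssim\nrm{\hB}$. By \eqref{eq:coerc},
\[
\tfrac2{100}|\brk{a,W}|\le\tfrac1{10}\big(\tfrac1{100}\nrm{a}^2+\nrm{W}^2\big)\le\tfrac1{10}\cP .
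\]
Thus, if $\eps_1$ is small,
\[
\cP'=-\cP+\tfrac2{100}\brk{a,W}+O(\cH^{3/2})\le-\tfrac45\cP .
\]
Hence $\cH(\tau)\lesssim\eps e^{-4\tau/5}$. Now \eqref{eq:Q} gives $|(e^\tau\cQ)'|\lesssim\eps^{3/2}e^{-\tau/5}$, which is integrable. We conclude that
\begin{equation}\label{eq:sharp}
\cQ(\tau)\lesssim\eps\,e^{-\tau} .
\end{equation}

\pfstep{Step 5: Return to the Minkowski energy}
By \eqref{eq:dens}, the density of the Minkowski energy on $\Sigma_\tau$ with respect to $d\mathrm{vol}_g$ is
\[
\tfrac12e^{s}\big(|E-\iota\hB|^2+|\hB^\top|^2\big)+\tfrac12e^{-s}\big(|E+\iota\hB|^2+|\hB^\top|^2\big).
\]
The second term has integral at most $\cH(\tau)$. For the first, note that $E-\iota\hB=W-(\iota\hB+\frac12a)$, so that \eqref{eq:coerc} applies. Also $t-|x|=e^{\tau-s}$, so $e^s\le e^\tau/u_0$ where $t-|x|\ge u_0$. By \eqref{eq:sharp}, the energy on $\Sigma_\tau\cap\{t-|x|\ge u_0\}$ is at most
\[
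\frac{e^\tau\cQ(\tau)}{u_0}+\cH(\tau)\lesssim\frac{\eps}{u_0}+\eps e^{-4\tau/5} .
\]
Energy cannot leave the forward cone $\{t-|x|\ge u_0\}$. So for fixed $t$ and large $\tau$, this quantity bounds the energy in $\{|x|\le t-u_0\}$ at time $t$. Letting $\tau\to\infty$ proves \eqref{eq:conf}.
\end{proof}

\appendix
\section{Coulomb gauges depending on time}\label{sec:gauge}
\subsection{The ball}
\begin{lemma}\label{lem:gaugeB}
Let $A$ be a smooth connection on $[-1,1]\times\overline\B$, with curvature $d\sigma\wedge E+B$ and $\nrm{B(\sigma)}\le\eps_0$. There is a smooth gauge in which each spatial connection $a(\sigma)$ is as in (U1), and $\nrm{A_\sigma}_{H^1}+\nrm{\rd_\sigma a}\lesssim\nrm{E}$ for each $\sigma$.
\end{lemma}
\begin{proof}
Let $a$ and $a'=O\cdot a$ be divergence free, with vanishing normal components and small $L^4$ norms. Let $\bar O$ be the mean of the matrix $O$. Since $\bar Oa$ and $a'\bar O$ are orthogonal to gradients, pairing $dO=Oa-a'O$ with $dO$ gives
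\[
\nrm{dO}^2\lesssim(\nrm{a}_{L^4}+\nrm{a'}_{L^4})\nrm{O-\bar O}_{L^4}\nrm{dO} .
\]
So $O$ is constant, and the gauge (U1) is unique up to constants.

The linearization of the gauge condition is a Neumann problem for $d^*d_a$, which is coercive on functions of mean zero. By the implicit function theorem, the gauge depends smoothly on $\sigma$ locally. The local choices differ by functions of $\sigma$ alone, so they can be patched over the interval. A further gauge transform depending only on $\sigma$, found by solving an ODE, gives $\int_\B A_\sigma\,dy=0$.

Finally, $\rd_\sigma a=E+dA_\sigma+[a,A_\sigma]$ is orthogonal to $dA_\sigma$. Hence
\[
\nrm{dA_\sigma}+\nrm{\rd_\sigma a}\lesssim\nrm{E}+\nrm{a}_{L^4}\nrm{A_\sigma}_{L^4},
\]
and the last term can be absorbed.
\end{proof}

\subsection{Hyperbolic space}\label{subsec:gaugeH}
\begin{lemma}\label{lem:gaugeH}
Let $A$ be a localized solution with $\cH(0)\le\eps_1$. There is a gauge on $\{\tau\ge0\}$ in which $a$ and $A_\tau$ are smooth functions of $\tau$ with values in $H^2(\HH^4)$, and \eqref{eq:coul} holds.
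\end{lemma}
\begin{proof}
We adapt the continuity argument of \cite{U1}.

\pfstep{Step 1: A compactly supported gauge at $\tau=0$}
View $\Sigma_0$ as the Poincar\'e ball $\{|z|<1\}$. The $L^2$ norm of 2-forms and the $L^4$ norm of 1-forms are conformally invariant, so in this step we use Euclidean norms. The connection is flat on a simply connected shell $\{r_1<|z|<1\}$. It therefore extends to $\{|z|\le2\}$ as a connection which is flat for $|z|>r_1$.

Let $b$ be its gauge (U1) on $\{|z|\le2\}$, so that $\nrm{b}_{H^1}\lesssim\eps_1^{1/2}$. On $\{r_1<|z|\le2\}$ we have $b=O^{-1}dO$ for a smooth map $O$ into $G$. There is $r\in(1,2)$ such that $\nrm{dO}_{H^1(|z|=r)}\lesssim\eps_1^{1/2}$. Since $H^2(\Sph^3)\subset C^0$, on this sphere $O$ is a constant times $\exp\xi$, with $\nrm{\xi}_{H^2}\lesssim\eps_1^{1/2}$.

Cutting off $\xi$ radially, we redefine $O$ on $\{|z|>r\}$ so that it is Lipschitz, constant near infinity, and $\nrm{dO}_{L^4(|z|>r_1)}\lesssim\eps_1^{1/2}$. Fix $r_2\in(r_1,1)$, and redefine $O$ on $\{|z|<r_2\}$ by inversion in the sphere $\{|z|=r_2\}$. Inversion preserves $\nrm{dO}_{L^4}$. Smooth the resulting Lipschitz map in the unit ball, without changing it near $|z|=1$. Then $b^0=O\cdot b$ is smooth, has compact support in $\HH^4$, and $\nrm{b^0}_{L^4}\lesssim\eps_1^{1/2}$.

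Extend this gauge by the condition $A_\tau=0$. We get a smooth path $b^\tau=b^0+\int_0^\tau E$ of compactly supported connections. For $\tau\in[-1,0]$ put $b^\tau=(1+\tau)b^0$. The whole path starts at $0$ and has curvature $O(\eps_1^{1/2})$ in $L^2$.

\pfstep{Step 2: Continuity}
Fix a small absolute constant $\eta$, with $\eps_1^{1/2}\ll\eta$. Let $I$ be the set of $\tau\ge-1$ for which there is $O$ with $O-1\in H^3(\HH^4)$ such that $a=O\cdot b^\tau$ obeys $d^*a=0$ and $\nrm{a}_{L^4}\le\eta$. For $\tau\in I$, Lemma \ref{lem:hardy} gives $\nrm{a}_{H^1}\lesssim\nrm{F_a}+\eta\nrm{a}_{H^1}$. So $\nrm{a}_{H^1}\lesssim\nrm{F_a}\ll\eta$. Similarly,
\[
\nrm{a}_{H^2}\lesssim\nrm{da}_{H^1}\lesssim\nrm{\D F_a}+\nrm{F_a}+\eta\nrm{a}_{H^2} .
\]
Thus $a$ is bounded in $H^2$, locally uniformly in $\tau$. The equation $dO=Ob^\tau-aO$ and the inequality $\nrm{O-1}\lesssim\nrm{dO}$ then bound $O-1$ in $H^3$. Taking weak limits shows that $I$ is closed.

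The operator $d^*d_a$ is a small perturbation of $d^*d:H^2\to L^2$. Since $a\in H^2$, it is an isomorphism $H^3\to H^1$. By the implicit function theorem and the improved bound $\nrm{a}_{L^4}\ll\eta$, the set $I$ is open. Hence $I=[-1,\infty)$.

The uniqueness argument of Lemma \ref{lem:gaugeB}, with $\bar O$ replaced by $1$, shows that $O$ is unique. So it depends smoothly on $\tau\ge0$. Pairing $\rd_\tau a=E+dA_\tau+[a,A_\tau]$ with $dA_\tau$ gives $\nrm{A_\tau}_{H^1}\lesssim\nrm{E}$ as before.
\end{proof}

\section{Excision of the interior}\label{sec:excise}
\begin{proof}[Proof of Lemma \ref{lem:excise}]
Rescale so that $r_n=1$. By (U4), the connections induced on $\Sph^3$ have only flat weak limits, and these are trivial. The embedding $H^1(\Sph^3)\subset L^4$ is compact, and $H^2$ gauge transforms can be approximated by smooth ones. So there are smooth gauges on $\Sph^3$ in which $\nrm{a_n}_{L^4(\Sph^3)}\to0$, and then $\nrm{da_n}_{L^2(\Sph^3)}\to0$ too. Extend these gauges to $\{r>0\}$ by the condition $a_r=0$, and drop the index $n$.

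Write $e=r^{-3}q\,dr+e^\top$. With $\dv_a$ the covariant divergence on the unit sphere, the Gauss equation reads
\begin{equation}\label{eq:gauss}
\rd_rq+r\dv_{a}e^\top=0 .
\end{equation}
We will redefine $a$ and $e^\top$ for $r<1$, and then define $q$ by integrating \eqref{eq:gauss} inwards from $r=1$. We must arrange that $a$, $e^\top$ and $q$ vanish near $r=0$.

Note that $\nrm{q(1)}_{L^2(\Sph^3)}\to0$. The component of $e$ in the center of $\g$ is gauge invariant and divergence free on $\R^4$. So the mean of $q(1)$ lies in $[\g,\g]$, the orthogonal complement of the center. Equation \eqref{eq:gauss} preserves this property.

\pfstep{Step 1: $1-h\le r\le1$} Cut off $e^\top$ to zero. Replace $a(r)$ by $a(\theta(r))$, where $0\le\theta'\le1$, $\theta(r)=r$ near $r=1$, and $\theta$ is constant near $r=1-h$. For fixed $n$, the energy in this layer is $O(h)$, and $a,q$ change by $O(h)$ in $C^1(\Sph^3)$. Choose $h=h_n<\frac18$ so small that these errors tend to zero.

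\pfstep{Step 2: $\frac34\le r\le1-h$} Take $e^\top=0$, and multiply $a$ by a cutoff in $r$ which brings it to zero. Then $q$ does not change. The energy is bounded by a constant times $\nrm{a}^2_{L^2}+\nrm{da}^2_{L^2}+\nrm{a}^4_{L^4}+\nrm{q}^2_{L^2}$, with norms on $\Sph^3$, and this tends to zero.

\pfstep{Step 3: $\frac12\le r\le\frac34$} Let $q_0=q(\frac34)$, and let $\bar q$ be its mean. Take $a=0$ and
\[
e^\top=-r^{-1}\phi(r)\,d\Delta_{\Sph^3}^{-1}(q_0-\bar q),
\]
where $\phi\in C_c^\infty(\frac12,\frac34)$ has integral $1$. Then $q(\frac12)=\bar q$, and the energy is $O(\nrm{q_0}^2)$.

\pfstep{Step 4: $r\le\frac12$} It remains to absorb the total charge $\bar q\in[\g,\g]$. Write $\bar q=\sum_{i=1}^Nc_i[\xi_i,\xi_i']$, where $\xi_i,\xi_i'\in\g$ are fixed and $|c_i|\lesssim|\bar q|$. Let $\zeta$ be the Hopf 1-form on $\Sph^3$, which is coclosed and has unit length. Choose $\phi_i\in C_c^\infty(\frac14,\frac12)$ with disjoint supports and $\int r\phi_i^2\,dr=1$. Set
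\[
a=\sum_i|c_i|^{1/2}\phi_i(r)\,\xi_i\,\zeta,\qquad e^\top=-\sum_i\operatorname{sgn}(c_i)|c_i|^{1/2}\phi_i(r)\,\xi_i'\,\zeta .
\]
Then $\dv_ae^\top=-\sum_ic_i\phi_i^2[\xi_i,\xi_i']$. By \eqref{eq:gauss}, $q=0$ for $r\le\frac14$. The energy in this region is $O(|\bar q|+|\bar q|^2)$, which tends to zero.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} S. Agmon and L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. \textbf{20} (1967).
\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation}, arXiv:2611.17243.
\bibitem{Don} H. Donnelly, \emph{The differential form spectrum of hyperbolic space}, Manuscripta Math. \textbf{33} (1981).
\bibitem{DJKM1} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. \textbf{27} (2017).
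\bibitem{DJKM2} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Universality of blow up profile for small blow up solutions to the energy critical wave map equation}, Int. Math. Res. Not. (2018).
\bibitem{Gr} R. Grinis, \emph{Quantization of time-like energy for wave maps into spheres}, Comm. Math. Phys. \textbf{352} (2017).
\bibitem{GKS} M. Gursky, C. Kelleher and J. Streets, \emph{A conformally invariant gap theorem in Yang-Mills theory}, Comm. Math. Phys. \textbf{361} (2018).
\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. \textbf{38} (2025).
\bibitem{JK} H. Jia and C. Kenig, \emph{Asymptotic decomposition for semilinear wave and equivariant wave map equations}, Amer. J. Math. \textbf{139} (2017).
\bibitem{KM} S. Klainerman and M. Machedon, \emph{Finite energy solutions of the Yang-Mills equations in $\R^{3+1}$}, Ann. of Math. \textbf{142} (1995).
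\bibitem{KT} J. Krieger and D. Tataru, \emph{Global well-posedness for the Yang-Mills equation in $4+1$ dimensions. Small energy}, Ann. of Math. \textbf{185} (2017).
\bibitem{Oh1} S.-J. Oh, \emph{Gauge choice for the Yang-Mills equations using the Yang-Mills heat flow and local well-posedness in $H^1$}, J. Hyperbolic Differ. Equ. \textbf{11} (2014); arXiv:1210.1558.
\bibitem{Oh2} S.-J. Oh, \emph{Finite energy global well-posedness of the Yang-Mills equations on $\R^{1+3}$: an approach using the Yang-Mills heat flow}, Duke Math. J. \textbf{164} (2015).
\bibitem{OT1} S.-J. Oh and D. Tataru, \emph{The Yang-Mills heat flow and the caloric gauge}, Ast\'erisque \textbf{436} (2022).
\bibitem{OT2} S.-J. Oh and D. Tataru, \emph{The hyperbolic Yang-Mills equation in the caloric gauge: local well-posedness and control of energy-dispersed solutions}, Pure Appl. Anal. \textbf{2} (2020).
\bibitem{OT3} S.-J. Oh and D. Tataru, \emph{The hyperbolic Yang-Mills equation for connections in an arbitrary topological class}, Comm. Math. Phys. \textbf{365} (2019); arXiv:1709.08604.
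\bibitem{OT4} S.-J. Oh and D. Tataru, \emph{The threshold conjecture for the energy critical hyperbolic Yang-Mills equation}, Ann. of Math. \textbf{194} (2021); arXiv:1709.08606.
\bibitem{Pil} M. Pillai, \emph{Global, non-scattering solutions to the energy critical Yang-Mills problem}, arXiv:1910.05394.
\bibitem{Sed} S. Sedlacek, \emph{A direct method for minimizing the Yang-Mills functional over 4-manifolds}, Comm. Math. Phys. \textbf{86} (1982).
\bibitem{ST} J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. \textbf{298} (2010).
\bibitem{Tau} C. H. Taubes, \emph{A framework for Morse theory for the Yang-Mills functional}, Invent. Math. \textbf{94} (1988).
\bibitem{U1} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.
\bibitem{U2} K. Uhlenbeck, \emph{Removable singularities in Yang-Mills fields}, Comm. Math. Phys. \textbf{83} (1982), 11--29.
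\end{thebibliography}

\end{document}
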